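\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\textbf{Step (#1)}.}

\begin{document}
\title[The construction of smooth approximations]{The construction of smooth approximations of RCD spaces with almost maximal volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-collapsed $\RCD(K,n)$ space with $n\geq 3$, we show that the region where small balls have almost maximal volume is a Ricci limit. Each relatively compact part of it is approximated by smooth weighted $n$-manifolds, and by smooth $(n+2)$-manifolds, whose Ricci curvature is at least $K-o(1)$. In particular, an $\RCD(n-1,n)$ space of almost maximal volume is a limit of closed manifolds with $Rc\geq n-1$. The proof has two parts. We build a Ricci flow out of the $\epsilon$-splitting maps of the space. We then prove a Hardy inequality for the negative Ricci curvature created by this flow, so that a change of conformal factor and weight can remove it.
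\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A geodesic ball with $Rc\geq 0$ and almost maximal volume is Gromov-Hausdorff close to a Euclidean ball, by a theorem of Colding \cite{Co}. Cheeger and Colding \cite{CC} deduced that its inner part has bi-H\"older Euclidean coordinates. Xu and Zhou \cite{XZ} gave a direct construction, on a smaller ball, of a harmonic map realizing the approximation. De Philippis and Gigli \cite{DG} extended Colding's theorem to the non-collapsed $\RCD(K,n)$ spaces $(X,d,\HH^n)$, which have $Rc\geq K$ only in a synthetic sense.

These results compare the space with a flat model, and leave a fixed error. To make the error arbitrarily small one needs curved models, and it is natural to ask that they keep the lower Ricci bound. This is the question whether a synthetic space is a Ricci limit space, that is, a limit of smooth manifolds with Ricci curvature bounded below. It arises even in the smooth theory, for the cross-sections of tangent cones; see \cite[Section 1.3]{BPS}.

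For $n=2$ the spaces are Alexandrov surfaces \cite{LS}, whose smoothing is classical. Non-negatively curved polyhedral $3$-manifolds were smoothed in \cite{LMPS}. Smoothing by Ricci flow is available for spaces already given as limits of manifolds \cites{ST,BCW}, and under two-sided curvature bounds \cite{CZM}. Honda and Zhang \cite{HZ} showed that RCD spaces with positive injectivity radius are $W^{1,p}$ Riemannian manifolds, and obtained smoothing results for them. Bi-Lipschitz charts at regular points were announced in \cite{OA}; we do not use them. None of these results gives smooth approximations with a lower Ricci bound near a general regular point, where singular points may be dense.

We recall three definitions. The density of $X$ at $x$ is $\Theta(x)=\lim_{r\to0}\HH^n(B_r(x))/(\omega_nr^n)\leq 1$. The \textbf{$\delta$-regular set} is
\[
\mathcal{R}_\delta=\{x\in X:\Theta(x)>1-\delta\}.
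\]
It is open and contains every regular point. Its complement has Hausdorff dimension at most $n-1$, and at most $n-2$ if $X$ has no boundary \cite{DG}. For $N>n$, the \textbf{Bakry-\'Emery tensor} of a weighted manifold $(M^n,g,e^{-\phi}\mathrm{vol}_g)$ is
\[
Rc_N=Rc+\nabla^2\phi-\frac{d\phi\otimes d\phi}{N-n}.
\]
Following \cite{CN}, a harmonic map $u:B_r(x)\to\RR^k$ with Gram matrix $G^{ab}=\langle\nabla u^a,\nabla u^b\rangle$ is an \textbf{$\epsilon$-splitting map} if
\[
\sup_{B_r(x)}|\nabla u^a|\leq1+\epsilon\qquad\text{and}\qquad\fint_{B_r(x)}|G-\Id|^2\leq\epsilon .
\]

In this paper we answer the question on $\mathcal{R}_\delta$ in every dimension $n\geq3$. Given $N>n$, let $\delta=\delta(n,N)$ be small. Then every relatively compact open subset of $\mathcal{R}_\delta$ is a limit, in distance and in measure, of smooth weighted $n$-manifolds with $Rc_N\geq K-o(1)$. It is therefore also a limit of Riemannian $(n+2)$-manifolds with $Rc\geq K-o(1)$. If $X=\mathcal{R}_\delta$ is compact, the approximating manifolds are closed. This is Theorem \ref{thm main}. The approximations are weighted or collapsed: we do not know whether $N=n$ is possible, and we prove nothing at points of smaller density.

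In Section \ref{sec flow} we construct a Ricci flow $g(t)$ starting from $X$. Splitting maps provide both the approximate initial metrics and the a priori estimates, because the third derivatives of their heat flows control the curvature.

For $n\geq4$ the flow cannot be expected to preserve $Rc\geq K$. Let $\ell\geq0$ be the smallest function with $Rc\geq(K-\ell)g$. In Section \ref{sec negative} we first show that $\ell$ is quadratic in the curvature. This is not enough. Along a cone singularity of codimension two it allows $\ell$ to keep a definite mass as $t\to0$, concentrating on a set of capacity zero. The main estimate, Theorem \ref{thm key}, bounds the mass of $\ell$ linearly by the Bochner term of any splitting map to $\RR^{n-2}$. It rests on the fact that the only harmful linear term in the evolution of $Rc$ is a divergence. As in \cite{BCW}, we treat the negative part of the curvature as a subsolution of $\partial_t-\Delta-R$.

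In Section \ref{sec existence} we combine this estimate with the sharp cone-splitting principle of Cheeger, Jiang and Naber \cite{CJN}. At each scale, either the mass of $\ell$ lies near an $(n-3)$-plane, where it is harmless, or it is controlled by a summable entropy pinching. This gives a Hardy inequality for $\ell$, and shows that $\ell\to0$ in $L^1$. We finish with a time change \cite{St}, in the way Carron, Mondello and Tewodrose \cite{CMT} used it for Kato bounds, and with the warped products of Lott \cite{Lo}.

\section{Ricci flow built from splitting maps}\label{sec flow}

From now on $n\geq3$, $(X,d,\HH^n)$ is an $\RCD(K,n)$ space, and $\Omega$ is open with compact closure in $\mathcal{R}_\delta$. We write $a\lesssim b$ or $a=O(b)$ for $|a|\leq C(n)b$. The symbol $\Psi$ denotes quantities depending only on $n,\delta$ that tend to $0$ with $\delta$, and $\Psi(\epsilon)$ those that tend to $0$ when both $\delta$ and $\epsilon$ do. We always take $\delta$ small, and we fix
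\[
p=\tfrac{19}{10},\qquad q=1+\tfrac1n,\qquad\sigma=\tfrac1{100},
\]
with dual exponents $p',q'$. By compactness and Bishop-Gromov, after rescaling we may assume
\[
|K|\leq\delta^5,\qquad\HH^n(B_r(x))\geq(1-2\delta)\omega_nr^n\quad\text{if } r\leq\delta^{-2},\ d(x,\Omega)\leq\delta^{-2}.
\]

To work with a complete space, let $\mathfrak r=\min\{1,(2-\delta d(\cdot,\Omega))_+\}$, and let $Z$ be $\{\mathfrak r>0\}$ with lengths multiplied by $\mathfrak r^{-1}$. On a ball $B_r(x)\subset Z$ with $r\leq\delta^{-1/2}$, the metric is $\mathfrak r(x)^{-1}d$ up to a factor $1+O(\delta r)$. Harmonic functions and Hessians on such a ball refer to this rescaled copy of $X$. We also write $d$ for the distance of $Z$. ``Near $\Omega$'' means within distance $C(n)$ of $\Omega$; there $Z$ and $X$ agree locally. If $\Omega=X$, then $Z=X$.

\subsection{Splitting maps at all scales}

We use the standard analysis on $X$: the Poincar\'e inequality, good cut-off functions, rectifiability and the area formula \cite{MN}; gradient estimates and Gaussian heat kernel bounds \cite{JLZ}; stability of harmonic functions and heat kernels (see \cite{AH}); volume convergence and the cone structure of tangent spaces \cite{DG}. The tangent module has dimension $n$, $\Delta=\tr\nabla^2$, and in the sense of measures \cites{Gi,Han,DG}
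\begin{equation}\label{bochner}
\Gamma_2(f):=\tfrac12\Delta|\nabla f|^2-\langle\nabla f,\nabla\Delta f\rangle\geq|\nabla^2f|^2+K|\nabla f|^2 .
\end{equation}
For a splitting map $u$ we define the measure
\[
\Gamma_u=\sum_a\big(\Gamma_2(u^a)-K|\nabla u^a|^2\big)+|K|\HH^n .
\]
By \eqref{bochner} and polarization, $|\nabla^2u|^2+|\Delta G|\lesssim\Gamma_u$.

Every ball of radius at most $\delta^{-1/2}$ carries a $\Psi$-splitting map to $\RR^n$. We recall the transformation theorem and the canonical Reifenberg theorem (\cite[Section 7]{CJN}, and \cites{BNS,HP} for RCD spaces). The case $k<n$ follows by completing $u$ to a splitting map to $\RR^n$.

\begin{lemma}\label{lem transformation}
Let $u:B_{2r}(x)\to\RR^k$ be an $\epsilon$-splitting map, with $\epsilon$ small. Let $f$ be a non-zero linear combination of its components, and put $c_f(y,\rho)^2=\fint_{B_\rho(y)}|\nabla f|^2$. For $y\in B_{3r/2}(x)$ and $\rho\leq r/8$, the function $f/c_f(y,\rho)$ is $\Psi(\epsilon)$-splitting on $B_\rho(y)$, and
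\[
\rho^2\fint_{B_\rho(y)}|\nabla^2f|^2\leq\Psi(\epsilon)c_f(y,\rho)^2 .
\]
In particular $c_f$ changes by a factor at most $1+\Psi(\epsilon)$ when $\rho$ is halved. If $k=n$, then $u$ is injective on $B_r(x)$, and $(\fint_{B_\rho(y)}G)^{-1/2}u$ is a $\Psi(\epsilon)\rho$-Gromov-Hausdorff approximation from $B_\rho(y)$ to a Euclidean ball, whose image contains the concentric ball of radius $\rho/2$.
\end{lemma}

Let $\lambda(x,r)$ be the infimum of $\fint_{B_{100r}(x)}(|G-\Id|+r|\nabla^2u|)$ over harmonic maps $u:B_{100r}(x)\to\RR^n$ with $|\nabla u^a|\leq2$.

\begin{lemma}\label{lem lambda}
For $r\leq\rho\leq\delta^{-1/4}$ we have $\fint_{B_\rho(x)}(\lambda(\cdot,r)/r)^p\leq\Psi\rho^{-p}$. Moreover $\lambda(\cdot,r)/r\to0$ in $L^p_{loc}$ as $r\to0$.
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$. Take a $\Psi$-splitting map $w$ to $\RR^n$ on a much larger ball, and let $\mathfrak m$ be the local maximal function of $|\nabla^2w|$, so that $\|\mathfrak m\|_{L^2(B_1)}\leq\Psi$. Fix $y\in B_1$ and put $\tau(r)=|(\fint_{B_r(y)}G)^{-1/2}|$. Lemma \ref{lem transformation} and the Poincar\'e inequality give
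\[
\tau(r)\lesssim r^{-\Psi},\qquad\tau(r/2)\leq\tau(r)\big(1+Cr\tau(r)\mathfrak m(y)\big).
\]
Use the first bound down to $r=(1+\mathfrak m)^{-2}$ and the second below that scale. We get $\tau\lesssim(1+\mathfrak m)^\Psi$, and so $\lambda(y,r)/r\lesssim\mathfrak m(1+\mathfrak m)^\Psi$. This proves the first claim and provides a dominating function.

Almost every $y$ is an $L^2$ Lebesgue point of $G$ and of the functions $\nabla^2w^i(\nabla w^j,\nabla w^k)$, with $G(y)$ invertible. Normalize $w(y)=0$, $G(y)=\Id$, and let $b^i_{jk}$ be the values of these functions at $y$. The Hessian of $w^i-\frac12b^i_{jk}w^jw^k$, hence also its Laplacian, has $L^2$ average $o(1)$ on $B_{400r}(y)$. By \eqref{bochner}, the Hessian of its harmonic replacement has $L^2$ average $o(1)$ on $B_{200r}(y)$. After normalizing the mean Gram matrix, the Poincar\'e inequality gives $\lambda(y,r)=o(r)$.
\end{proof}

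\subsection{The approximate initial metrics}

The next lemma is a Reifenberg construction (compare \cite[Appendix 1]{CC} and \cite{FIKLN}) in which we keep track of the local error.

\begin{lemma}\label{lem gluing}
For small $r_0$ there are a complete manifold $(M_0,\hat g)$ of bounded geometry, and a map $\Phi:Z\to M_0$ with $\Psi r_0$-dense image, such that
\[
|d_{\hat g}(\Phi x,\Phi y)-d(x,y)|\leq\Psi\cdot(d(x,y)+r_0).
\]
There is also a linear operator $f\mapsto f^\flat$ from Lipschitz functions with $L^2$ Hessian to $C^\infty(M_0)$ with the following property. Put $B=B_{Cr_0}(x)$, $L_f=\sup_B|\nabla f|$ and
\[
e_f=\fint_B|\nabla^2f|+L_f\Big(\frac{\lambda(x,Cr_0)}{r_0}+\delta\mathbf 1_{\{d(x,\Omega)>1/(2\delta)\}}\Big).
\]
Then at each point $z$ with $d_{\hat g}(z,\Phi x)\leq r_0$,
\begin{gather*}
|f^\flat(z)-f(x)|+r_0|\nabla f^\flat|(z)\lesssim r_0L_f,\qquad|\nabla^2f^\flat|(z)\lesssim e_f,\\
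\fint_{B_{r_0}(x)}\big||\nabla f|^2-|\nabla f^\flat|^2(z)\big|\lesssim r_0e_fL_f .
\end{gather*}
\end{lemma}

\begin{proof}
Use $r_0$ as the unit of length, and let $\{x_a\}$ be a maximal $1$-separated set. Choose $u_a$ realizing $\lambda(x_a,1)$ up to a factor $2$, with $u_a(x_a)=0$. Below $\lambda\leq\Psi$ is the largest error among the nearby charts, increased by the local relative oscillation of $\mathfrak r$.

Since the tangent module has dimension $n$,
\[
\Big|\nabla f-\sum_j\langle\nabla f,\nabla u_a^j\rangle\nabla u_a^j\Big|\lesssim|G_{u_a}-\Id|\,|\nabla f| .
\]
Applying the Poincar\'e inequality to the coefficients, we find affine functions $\mathcal A_af$ on $\RR^n$, linear in $f$, such that $f-(\mathcal A_af)\circ u_a$ has $W^{1,1}(B_{50}(x_a))$ norm $O(e_f)$. Take $f=u_b^i$ and use the gradient estimate. For $d(x_a,x_b)\leq40$ we get rigid motions $O_{ba}$ with $|u_b-O_{ba}u_a|\lesssim\lambda$ on $B_{40}(x_a)$. They satisfy the cocycle condition up to $O(\lambda)$.

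Let $\chi\in C_c^\infty(B_5(0))$ equal $1$ on $B_4(0)$, and put $F(z)=(\chi(z)z,\chi(z))$. The maps
\[
E_a=(F\circ O_{ba})_b:B_{20}(0)\longrightarrow\textstyle\bigoplus_b\RR^{n+1}
\]
are embeddings with uniform bounds, and $E_b\circ O_{ba}-E_a=O(\lambda)$ in each $C^k$ on overlaps. Let $\pi_a$ be the nearest point projection to the image of $E_a$, and $N_a(w)$ the normal projector at $\pi_a(w)$. On a tubular neighborhood of fixed width of $\bigcup_aE_a(B_2(0))$, take a partition of unity $\chi_a$ with uniform bounds, supported near $E_a(B_3(0))$. Let $N(w)$ be the orthogonal projector nearest to $\sum\chi_aN_a(w)$, and set
\[
M_0=\Big\{w:\ N(w)\sum_a\chi_a(w)(w-\pi_aw)=0\Big\}.
\]
By the implicit function theorem, $M_0$ is a normal graph of $C^k$ size $O(\lambda)$ over each $E_a(B_{10}(0))$. This gives charts $\psi_a$ with $\psi_b^{-1}\psi_a=O_{ba}+O(\lambda)$ in $C^k$. Define
\[
\hat g=\sum\chi_a(\psi_a^{-1})^*g_{\RR^n},\qquad f^\flat=\sum\chi_a\cdot(\mathcal A_af)\circ\psi_a^{-1},
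\]
and $\Phi(x)=\psi_a(u_a(x))$ with $x_a$ nearest to $x$. Then $\psi_a^*\hat g=g_{\RR^n}+O(\lambda)$ in $C^k$. The coefficients of $\mathcal A_af-(\mathcal A_bf)\circ O_{ba}$ are $O(e_f)$. All the claims follow.
\end{proof}

\subsection{The heat flow of splitting maps}

For a Ricci flow $g(t)$ we write $\Box=\partial_t-\Delta$, and $d_t,\mu_t,R$ for the distance, volume and scalar curvature. If $\Box f=0$ and $h=\nabla^2f$, then
\begin{equation}\label{evolution}
\Box|\nabla f|^2=-2|h|^2,\qquad(D_t-\Delta)df=0,\qquad(D_t-\Delta)h=Rm*h,
\end{equation}
where $D_t$ is the time derivative in Uhlenbeck's frame. So $h$, like $Rc$ and $Rm$, solves a linear system with coefficients $O(|Rm|)$. By \emph{interior estimates} we mean the linear parabolic estimates on parabolic balls of radius comparable to $\sqrt t$.

Let $\mu_0$ be the Hausdorff measure of $Z$. Balls $B_r$ refer to $d$. For $0\leq s\leq t$ we put
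\[
A_{t,s}\varphi(x)=t^{-n/2}\int e^{-d(x,y)/\sqrt t}\varphi(y,s)\,d\mu_s(y),\qquad A_t=A_{t,0}.
\]

\begin{theorem}\label{thm flow}
The space $Z$ is a smooth manifold $M$ carrying a complete Ricci flow $g(t)$, $t\in(0,1]$, such that for some $\eta=\Psi$
\begin{gather}
t^{1+k/2}|\nabla^kRm|\leq C(n,k)\eta,\quad\mathrm{inj}_{g(t)}\geq\sqrt t/\eta,\quad|d_t-d|\leq\eta(d+\sqrt t),\label{basic}\\
r^{-n}\int_{B_r(x)}(s|Rm|)^2d\mu_s\lesssim(s/r^2)^{9/10}\qquad(\sqrt s\leq r\leq1).\label{decay}
\end{gather}
Lipschitz functions $f$ with $L^2$ Hessian and support near $\Omega$ extend to solutions $f(t)$ of the heat equation, linearly on any finite-dimensional space, so that for every constant $c$
\begin{gather}
|\nabla f(t)|\leq\Lip f,\qquad|f(t)-f|\lesssim\sqrt t\Lip f,\label{lip}\\
|\nabla^2f(t)|+\sqrt t|\nabla^3f(t)|\lesssim(A_t|\nabla^2f|^p)^{1/p},\label{hess}\\
\big||\nabla f(t)|^2-c\big|+\sqrt t\big|\nabla|\nabla f(t)|^2\big|\lesssim\big(A_t||\nabla f|^2-c|^q\big)^{1/q}+tA_t|\nabla^2f|^2.\label{gram}
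\end{gather}
Finally, let $f$ be as in Lemma \ref{lem transformation}, multiplied by a good cut-off equal to $1$ on $B_{3r/2}(x)$. For $y\in B_r(x)$, $t\leq\epsilon r^2$ and $c=c_f(y,\sqrt t)$, we have at $y$
\begin{equation}\label{linear}
\big||\nabla f(t)|-c\big|+\sum_{k=2}^4t^{(k-1)/2}|\nabla^kf(t)|\leq\Psi(\epsilon)\,c .
\end{equation}
\end{theorem}

\begin{proof}
Run the bounded curvature Ricci flow from $(M_0,\hat g)$. Let $P(x,t;y,s)$ be the kernel and $P_{t,s}$ the solution operator of $\Box-R$. Fix a small $\eta_0(n)$. For a short time the following hold:
\begin{equation}\label{bootstrap}
\begin{gathered}
t|Rm|\leq\eta_0,\qquad\mathrm{inj}\geq\sqrt t,\qquad|d_t-d_{\hat g}|\leq\eta_0(d_{\hat g}+\sqrt t),\\
\int_0^t(P_{t,s}|Rm|^{q'})^{1/q'}ds\leq\eta_0 .
\end{gathered}
\end{equation}
We show that on any subinterval of $(0,1]$ starting at $0$ where they hold, they hold with $\Psi$ in place of $\eta_0$ and with $\mathrm{inj}\geq\sqrt t/\Psi$. By continuity the flow then exists up to time $1$ with these better bounds.

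\step{1} By \cite[Proposition 3.1]{BCW}, the first two conditions imply
\begin{equation}\label{gauss}
P(x,t;y,s)\lesssim(t-s)^{-n/2}\exp\Big(-\frac{d_s(x,y)^2}{C(t-s)}\Big).
\end{equation}
By the third, balls of radius $r\in[\sqrt s,\delta^{-1/2}]$ have $\mu_s$-volume comparable to $r^n$, and larger ones grow at a small exponential rate. So $P_{t,s}1\lesssim1$.

Suppose $\varphi\geq0$ is bounded and $\Box\varphi\leq C|Rm|\varphi$. By Duhamel's formula and H\"older's inequality,
\[
\varphi(t)\lesssim(P_{t,0}\varphi^q)^{1/q}+\int_0^t(P_{t,s}|Rm|^{q'})^{1/q'}(P_{t,s}\varphi^q)^{1/q}ds .
\]
For $\epsilon>0$, the finite number $a=\sup\varphi/(P_{t,0}(\varphi^q+\epsilon))^{1/q}$ therefore satisfies $a\lesssim1+\eta_0a$, by the semigroup property. Hence
\begin{equation}\label{khas}
\varphi(t)\lesssim(P_{t,0}\varphi^q)^{1/q}\lesssim(P_{t,0}\varphi^p)^{1/p}.
\end{equation}
This is Khasminskii's argument.

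\step{2} Let $f(t)$ be the heat flow of $f^\flat$, and $h$ its Hessian. From \eqref{evolution}, \eqref{khas} and $|R|\leq\sigma/s$,
\begin{equation}\label{pre}
\begin{gathered}
|h(t)|^p\lesssim P_{t,0}|\nabla^2f^\flat|^p,\\
\big||\nabla f(t)|^2-c\big|\lesssim\big(P_{t,0}||\nabla f^\flat|^2-c|^q\big)^{1/q}+\int_0^t(t/s)^\sigma P_{t,s}|h|^2ds .
\end{gathered}
\end{equation}
Now let $f$ and $c=c_f(y,\sqrt t)$ be as in \eqref{linear}, on any ball of $Z$ with $r\leq\delta^{-1/4}$. By Lemmas \ref{lem transformation}--\ref{lem gluing}, on balls of radius $\rho$ in the inner region
\[
|\nabla f^\flat|\lesssim c_f,\qquad\fint\big||\nabla f^\flat|^2-c_f^2\big|\leq\Psi(\epsilon)c_f^2,\qquad\rho^p\fint|\nabla^2f^\flat|^p\leq\Psi(\epsilon)c_f^p .
\]
Here, and in $c$, radii below $r_0$ are replaced by $r_0$ in $c_f$. Since $c_f$ grows polynomially with the radius, \eqref{gauss} and \eqref{pre} give $\sqrt t|h|\leq\Psi(\epsilon)c$. In the last integral of \eqref{pre}, bound $|h|^{2-p}$ pointwise by this estimate at time $s$, and $|h|^p$ by the semigroup property. The resulting factor $(s/t)^{p/2-1-\sigma}$ is integrable. With interior estimates we obtain \eqref{linear}.

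\step{3} Fix $(x,t)$. Let $w$ be a $\Psi$-splitting map to $\RR^n$ on a ball of radius $L^2\max\{\sqrt t,r_0\}$ about a point corresponding to $x$, where $L\to\infty$ slowly as $\delta\to0$. On the $\hat g$-ball of radius $L\sqrt t$, Step (2) gives
\[
|G(t)-\Id|+\sqrt t|\nabla^2w|+t|\nabla^3w|\leq\Psi,\qquad|w(t)-w^\flat|\leq\int_0^t|\Delta w|\,ds\leq\Psi\sqrt t .
\]
The Ricci identity gives $t|Rm|\leq\Psi$. On this ball $w(t)$ is a local diffeomorphism, and $w^\flat$ is a $\Psi\sqrt t$-Gromov-Hausdorff approximation. Lifting segments, we get an inverse branch of $w(t)$ on a Euclidean ball of radius $L\sqrt t/2$. By uniqueness of lifts, its image contains the $\hat g$-ball of radius $L\sqrt t/4$. This improves the injectivity radius bound. It also gives $|d_t-d_{\hat g}|\leq\Psi\sqrt t$ at distances up to $10\sqrt t$, and then the improved distance bound by subdividing geodesics.

Apply \eqref{linear} to all linear combinations of the $w^i$. For $s\leq t$ it gives $|G(s)^{-1}|\lesssim(t/s)^\Psi$, hence $s|Rm|\lesssim(t/s)^\Psi s|\nabla^3w|$. By \eqref{pre} and interior estimates, the $\mu_s$-average of $(s|Rm|)^p$ on a ball of radius $\sqrt t$ is $O((s/t)^{p/2-\Psi})$. This proves \eqref{decay}. Since $q'>p$ and $s|Rm|\leq\Psi$, it also improves the last condition in \eqref{bootstrap}.

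\step{4} Let $r_0\to0$ along a sequence. By Hamilton's compactness theorem, applied on each component, the flows subconverge to $(M,g(t))$. The maps $\Phi$ subconverge to a map $Z\to M$ satisfying the distance bound in \eqref{basic} for every $t$, with $\sqrt t$-dense image. As $d_1\leq t^{-\sigma}d_t$, this map is continuous. It is also injective and proper with dense image, hence a homeomorphism.

For $f$ supported near $\Omega$, Lemma \ref{lem lambda} gives $e_f\to|\nabla^2f|$ in $L^p$. So \eqref{pre} and interior estimates yield \eqref{hess} and \eqref{gram} in the limit. The time integral converges uniformly at $s=0$ because $|h|\lesssim\Lip f/\sqrt s$. This bound on $h$, and \eqref{khas} applied to $(|\nabla f(t)|-\Lip f)_+$, give \eqref{lip}.
\end{proof}

\subsection{The initial metric of the flow}

Put $\omega_t(x)=\int_0^t\sup_{B_{5\sqrt s}(x)}|Rm|(\cdot,s)\,ds$. For any fixed $a=a(n)$ we have
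\[
e^{a\omega_t}-1\lesssim\int_0^t(t/s)^\sigma\sup_{B_{5\sqrt s}(x)}|Rm|\,ds .
\]
So \eqref{decay} and interior estimates give
\begin{equation}\label{omega}
\int_{B_1(x)}(e^{a\omega_t}-1)\,d\mu_\tau\lesssim t^{1/3}\qquad(0\leq\tau\leq t).
\end{equation}
In particular $g(t)$ converges almost everywhere, for $\mu_0$ and for $\mu_1$, to a measurable metric $g_0$ with $e^{-C\omega_t}g(t)\leq g_0\leq e^{C\omega_t}g(t)$.

\begin{prop}\label{prop initial}
Near $\Omega$ we have $\HH^n=\mathrm{vol}_{g_0}$, and $\mu_t\to\HH^n$ in total variation. Smooth functions $f$ on $M$ lie in $W^{1,2n}_{loc}(X)$ there, with $|\nabla f|_X=|\nabla f|_{g_0}$. For open $U$ near $\Omega$, $C_c^\infty(U)$ is dense in $W_0^{1,2}(U)$.
\end{prop}

\begin{proof}
Let $w$ be a local $\Psi$-splitting map to $\RR^n$, and $T=(\fint_{B_{\sqrt t}(x)}G)^{-1/2}$. By \eqref{linear}, $Tw(t)$ is an almost isometric chart on $B_{10\sqrt t}(x)$, and $|T(w(t)-w)|\leq\Psi\sqrt t$. So $\vartheta_t=w(t)^{-1}\circ w$ is a well defined continuous injection moving points by at most $\sqrt t$. By the area formula, it pushes $(\det G/\det G(t)\circ\vartheta_t)^{1/2}\HH^n$ to $\mu_t$.

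We have $G\leq C\,G(t)\circ\vartheta_t$ by \eqref{linear}, and $G(t)\circ\vartheta_t\to G$ almost everywhere by \eqref{gram}. Hence $\mu_t\to\HH^n$ weakly. By \eqref{omega}, $\mu_t\to\mathrm{vol}_{g_0}$ in total variation. This proves the first claim.

For smooth $f$, the same facts show that $|\nabla(f\circ\vartheta_t)|_X\leq C_fe^{C\omega_1}$, and that this gradient tends to $|\nabla f|_{g_0}$ almost everywhere. By lower semicontinuity, $|\nabla f|_X\leq|\nabla f|_{g_0}$. Thus, in smooth coordinates on $M$, the Gram matrix of the coordinates on $X$ is at most $g_0^{-1}$. The area formula, applied on Lipschitz pieces, and $\HH^n=\mathrm{vol}_{g_0}$ show that the two matrices have equal determinants. So they are equal.

Finally, let $f$ be Lipschitz on $X$ with compact support. Discretizing at scale $\sqrt t$ with a smooth partition of unity gives smooth $f_t\to f$ with $|\nabla f_t|_{g(t)}\lesssim\Lip f$. By \eqref{omega} they are bounded in $W^{1,2}(X)$. Mazur's lemma gives the density.
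\end{proof}

The extensions in Theorem \ref{thm flow} and Proposition \ref{prop initial} use only that $\mathfrak r=1$ nearby. So they are valid within distance $1/(3\delta)$ of $\Omega$.

\section{The negative part of the Ricci curvature}\label{sec negative}

We write $\ell=(K-\lambda_{\min}(Rc))_+$. Enlarging $\eta$, we have $\ell\lesssim\eta/t$, and also $|Rc|\lesssim R+C\ell+C$.

Our cut-off functions $\zeta$ at scale $r$ are Lipschitz cut-offs of $Z$, mollified at scale $\sqrt s$ at time $s$. They satisfy $r|\nabla\zeta|+r\sqrt s(|\nabla^2\zeta|+|\partial_s\zeta|)\lesssim1$, and the corresponding higher bounds. We often use the identity
\begin{equation}\label{dual}
\frac d{ds}\int\varphi H\,d\mu_s=\int\big(H(\Box-R)\varphi+\varphi(\partial_s+\Delta)H\big)d\mu_s .
\end{equation}

\subsection{A quadratic estimate}

\begin{prop}\label{prop quadratic}
For $x$ near $\Omega$ and $t\leq1$,
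\[
\ell(x,t)\lesssim t+\frac1t\int_0^t(t/s)^{1/4}\,s\,A_{t,s}|Rm|^2(x)\,ds .
\]
\end{prop}

\begin{proof}
\step{1} Fix a large $L=L(n)$, let $d(x,\Omega)\leq1/(4\delta)$, and rescale so that $t=1$. In Steps (1)--(3) constants may depend on $L$. Put
\[
\mathcal Q=\int_0^1s^{1-\sigma}\int_{B_{20L}(x)}|Rm|^2d\mu_s\,ds .
\]
By \eqref{basic} and \eqref{decay}, $\mathcal Q\leq\Psi$. Take $g(1)$-normal coordinates $y$ on $U=\{|y|<10L\}$, and put $k_s=\Id-g(s)^{-1}$ for $0\leq s\leq1$. By interior estimates, $\|k_s\|_{C^5}^2\lesssim\mathcal Q$ for $s\geq\frac12$.

Let $\varpi=\mathcal Q^{1/2}+\int_0^1s^{-\sigma/8}|Rm|\,ds$. We have $|g(s)|+|g(s)^{-1}|\lesssim s^{-\Psi}$. Integrating in time, each algebraic expression in $g(s)$ used below is $O(\varpi)$ if it vanishes at $\Id$, and $O(\varpi^2)$ if it vanishes there to second order. Similarly $|\partial k_s|\lesssim s^{-\Psi}(\mathcal Q^{1/2}+\int_s^1|\nabla Rc|\,d\tau)$. The Cauchy-Schwarz and Hardy inequalities in time, and interior estimates, give
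\begin{equation}\label{small}
\int_U\varpi^2dy+\int_0^1s^{-\Psi}\int_U|\partial k_s|^2dy\,ds\lesssim\mathcal Q .
\end{equation}

Let $\Delta_0$ be the Euclidean Laplacian, and $\varrho$ the linearized Ricci operator:
\[
2\varrho(k)_{ij}=-\Delta_0k_{ij}+\partial_i\partial_lk_{lj}+\partial_j\partial_lk_{li}-\partial_i\partial_j\tr k .
\]
For $s>0$ we can write
\begin{equation}\label{expand}
Rc^{ij}=\varrho(k_s)_{ij}+\partial Q_1+Q_2,\qquad|Q_1|\lesssim s^{-\Psi}|k_s||\partial k_s|,\quad|Q_2|\lesssim s^{-\Psi}|\partial k_s|^2 .
\end{equation}
By \eqref{small}, $Q_1,Q_2$ have space-time $L^1$ norm $O(\mathcal Q)$. The linearized Bianchi identity gives $2\varrho\circ\varrho=-\Delta_0\varrho$. Since $\partial_sk_{ij}=-2Rc^{ij}$,
\begin{equation}\label{heatrho}
(\partial_s-\Delta_0)\varrho(k_s)=-2\varrho(\partial Q_1+Q_2).
\end{equation}

\step{2} We claim that for $0\leq\varphi\in C_c^\infty(\{|y|<3L\})$,
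\begin{equation}\label{linbochner}
\langle\varrho(k_0)_{11}-K,\varphi\rangle\geq-C_\varphi(\mathcal Q+K^2).
\end{equation}
Let $u=y+v$ be the harmonic replacement of $y$ on $U\subset X$. By Proposition \ref{prop initial}, the vector field $(dy/d\HH^n)\partial_i$ is divergence free on $X$, and it differs from $\nabla y_i$ by $O(\varpi)$. Hence $\|v\|_{W^{1,2}}^2\lesssim\mathcal Q$. On $\{|y|<8L\}$ the gradient estimate gives $|\nabla u|\lesssim1$. It follows that there $|v|\leq1$ and $\|G_u-\Id\|^2_{L^2}\lesssim\mathcal Q$.

Write $\approx$ for equality up to $C_\varphi\mathcal Q$. Then
\begin{align*}
\int\langle\nabla y_1,\nabla v_1\rangle\Delta_0\varphi\,d\HH^n&\approx\int\partial_1v_1\,\Delta_0\varphi\,dy=\int\partial_jv_1\,\partial_j\partial_1\varphi\,dy\\
&\approx\int\langle\nabla v_1,\nabla\partial_1\varphi\rangle d\HH^n=-\int\langle\nabla y_1,\nabla\partial_1\varphi\rangle d\HH^n\\
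&\approx\int\big((k_0)_{1j}-\tfrac12\delta_{1j}\tr k_0\big)\partial_j\partial_1\varphi\,dy .
\end{align*}
We have $|\nabla u_1|^2-1=-(k_0)_{11}+2\langle\nabla y_1,\nabla v_1\rangle+|\nabla v_1|^2$, and $\Delta(\varphi\circ u)=\partial_i\partial_j\varphi(u)G_u^{ij}$. Therefore
\[
2\langle\varrho(k_0)_{11},\varphi\rangle\approx\int(|\nabla u_1|^2-1)\Delta_0\varphi\,d\HH^n\approx\int_{\{|y|<8L\}}(|\nabla u_1|^2-1)\Delta(\varphi\circ u)\,d\HH^n .
\]
By \eqref{bochner}, the last integral is at least $2K\int|\nabla u_1|^2\varphi(u)\,d\HH^n$. This equals $2K\int\varphi\,dy$ up to $C_\varphi|K|\mathcal Q^{1/2}$, which proves \eqref{linbochner}.

\step{3} Take the Dirichlet heat kernel of $\{|y|<\rho\}$ with pole $0$ at time $1-s$, extend it by zero, and average over $\rho\in(L,2L)$ with a smooth weight. The result $\varphi(y,s)\geq0$ is smooth away from $(0,1)$. It satisfies $0\leq(\partial_s+\Delta_0)\varphi\leq C(n)e^{-L^2/C(n)}$.

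Test \eqref{heatrho} against $\varphi$. For $s\geq\frac12$ the right side is pointwise $O(\mathcal Q)$, and for $s\leq\frac12$ we integrate by parts. At $s=0$ use \eqref{linbochner}. In the term containing $(\partial_s+\Delta_0)\varphi$ use \eqref{expand} and $Rc\geq(K-\ell)g$. Since $\varrho(k_1)=Rc$ at $x$, and the direction $\partial_1$ is arbitrary,
\[
\ell(x,1)\leq C(n)e^{-L^2/C(n)}\int_0^1s^{-\sigma}\int_{B_{3L}(x)}\ell\,d\mu_s\,ds+C_L(\mathcal Q+K^2).
\]

\step{4} Undo the scaling. Write the first term on the right as $\mathcal T\ell$, and put $\mathcal K\varphi=t^{-1}\int_0^t(t/s)^{1/4}A_{t,s}\varphi\,ds$. Farther from $\Omega$, use $\ell\lesssim|Rm|+1$ and interior estimates. Then on all of $M\times(0,1]$,
\[
\ell\leq\mathcal T\ell+C_L\psi,\qquad\psi=t+\mathcal K\big(s|Rm|^2+(1+|Rm|)\mathbf 1_{\{d(\cdot,\Omega)>1/(5\delta)\}}\big).
\]
By Fubini, $\mathcal T\psi\leq Ce^{CL-L^2/C}\psi\leq\psi/2$ for $L$ large. By \eqref{decay}, $\ell$ is finite in the norm $\sup_{x,t}t^{2/3}\int_{B_1(x)}\ell\,d\mu_t$, for which $\mathcal T$ is a contraction. Iterating, we get $\ell\leq2C_L\psi$. Near $\Omega$ the distant term in $\psi$ is $O(t)$.
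\end{proof}

\begin{cor}\label{cor L1}
For $x$ near $\Omega$ and $\sqrt s\leq r\lesssim1$,
\[
r^{2-n}\int_{B_r(x)}|Rc|\,d\mu_s\lesssim(r^2/s)^{1/10}.
\]
\end{cor}

\begin{proof}
Rescale so that $r=1$. The bound for $\ell$ follows from Proposition \ref{prop quadratic} and \eqref{decay}. Since $\Box R=2|Rc|^2$, \eqref{dual} and \eqref{decay} give
\[
\Big|\frac d{ds}\int R\zeta\,d\mu_s\Big|\lesssim\int_{B_3(x)}(|Rm|^2+s^{-1/2}|Rm|)\,d\mu_s\lesssim s^{-11/10}.
\]
Integrate in $s$.
\end{proof}

\subsection{The lower bound of scalar curvature}

\begin{lemma}\label{lem weight}
There is $\eta_1(n)>0$ with the following property. Let $(\partial_s+\Delta)H=VH$ on $M\times(0,t]$, where $s|V|+s^{3/2}|\nabla V|\leq\eta_1$. Assume that $H$ is bounded on compact time intervals, and that $\log H(t)$ is bounded and Lipschitz. Then for all sufficiently small $s<s'$,
\[
\sqrt s|\nabla\log H|\leq\sigma,\qquad(s/s')^\sigma\lesssim H(x,s)/H(x,s')\lesssim(s'/s)^\sigma .
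\]
\end{lemma}

\begin{proof}
The function $f=\log H$ solves $(\partial_s+\Delta)f=V-|\nabla f|^2$. By Bochner's formula and the maximum principle, $m(s)=\sup|\nabla f|$ satisfies $-m'\leq C\eta m/s+\eta_1s^{-3/2}$. Hence $m\leq C\eta_1s^{-1/2}+C_Hs^{-C\eta}$. For small $s$ we then have $|(\partial_s+\Delta)f|\lesssim\eta_1/s$. Averaging against a cut-off at scale $\sqrt s$ gives $|f(x,s)-f(x,s')|\lesssim\eta_1$ for $s'\in[s,2s]$.
\end{proof}

For such $H$, small $s\leq s'$ and $\varphi\geq0$, Fubini gives
\begin{equation}\label{fubini}
\int(A_{s',s}\varphi)H\,d\mu_{s'}\lesssim(s'/s)^\sigma\int\varphi H\,d\mu_s .
\end{equation}
A unit scale cut-off can be inserted on both sides, at the cost of $C\sqrt{s'}$ times the right side localized by an exponentially decaying weight.

\begin{prop}\label{prop scalar}
We have $R\geq-C(n)$ near $\Omega$. If $\Omega=X$, then $R\geq nK$.
\end{prop}

\begin{proof}
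Let $H$ be as in Lemma \ref{lem weight} with $V=R$. Let $\zeta$ be a unit scale cut-off near $\Omega$, with $\zeta=1$ if $\Omega=X$. Put
\begin{gather*}
a(s)=\int RH\zeta\,d\mu_s,\qquad\beta(s)=\int\ell H\zeta\,d\mu_s,\\
\alpha(s)=s\int|Rc|^2H\zeta\,d\mu_s,\qquad\tilde\alpha(s)=s\int|Rm|^2H\zeta\,d\mu_s .
\end{gather*}
We work on a short interval $(0,s_1]$ where Lemma \ref{lem weight} applies, and show that $\beta(s)\to0$. The constants $C_H$ may depend on $H,s_1$ and $\zeta$.

By \eqref{decay}, $\alpha\leq C_Hs^{-1/5}$. Proposition \ref{prop quadratic} and \eqref{fubini} give
\[
\beta(s)\lesssim\int_0^s(\tau/s)^{1/2}\tilde\alpha(\tau)\frac{d\tau}\tau+C_Hs^{1/3}.
\]
The identity $D_tRm=\nabla^2Rc+Rc*Rm$ gives, at each point,
\[
|Rm|(s)\lesssim\int_s^{s_1}(\tau/s)^\sigma|\nabla^2Rc|(\tau)\,d\tau+C_Hs^{-\sigma}.
\]
By Cauchy-Schwarz and interior estimates for $Rc$, it follows that
\[
\tilde\alpha(s)\lesssim\int_{s/2}^{s_1}(s/\tau)^{1/2}\alpha(\tau)\frac{d\tau}\tau+C_Hs^{1/3}.
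\]
Combining these, we obtain
\begin{equation}\label{beta}
\beta(s)\lesssim\int_0^{s_1}\min\{s/\tau,\tau/s\}^{1/3}\alpha(\tau)\frac{d\tau}\tau+C_Hs^{1/3}.
\end{equation}

By \eqref{dual} and Corollary \ref{cor L1}, $|a'-2\alpha/s|\leq C_Hs^{-2/3}$. So $a$ is bounded above. Since $s|Rc|\lesssim\eta$,
\[
\alpha\leq C\eta(a+C\beta)+C_H\leq C\eta\beta+C_H .
\]
The operator in \eqref{beta} is bounded both on bounded functions and on functions of size $s^{-1/5}$. As $\eta$ is small, iteration shows that $\alpha$ and $\beta$ are bounded. Then $a$ is bounded below: indeed $a\geq-n\beta+nK\int H\zeta\,d\mu_s$, and the last integral has an integrable derivative by \eqref{dual}. Hence $\int_0^{s_1}\alpha\,ds/s<\infty$, and \eqref{beta} gives $\beta(s)\to0$.

Now $\varphi=(nK-R)_+\leq n\ell$ satisfies $\Box\varphi\leq0$. By \eqref{dual},
\[
\int\varphi H\zeta\,d\mu_t\leq\int_0^t\!\!\int n\ell\,\big(2|\nabla H||\nabla\zeta|+H|(\partial_s+\Delta)\zeta|\big)d\mu_s\,ds .
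\]
Let $H(t)$ approximate a Dirac mass at the center of $\zeta$. By \eqref{gauss} and interior estimates, $H+\sqrt s|\nabla H|\lesssim s^{-\sigma}$ where $\zeta$ is not constant. So the right side is $O(1)$ by Corollary \ref{cor L1}. It vanishes if $\zeta=1$.
\end{proof}

\subsection{The estimate by splitting maps to $\RR^{n-2}$}

For harmonic $f$, the function $|\nabla f|^2$ is locally bounded, and subharmonic up to a Lipschitz function. So every point is a Lebesgue point of the Gram matrix of a splitting map, and we use this representative.

\begin{lemma}\label{lem null}
Let $u$ be a splitting map to $\RR^{n-2}$ near $\Omega$. Then $\Gamma_u(\{\Theta<1,\ \det G>0\})=0$.
\end{lemma}

\begin{proof}
Testing $\Delta G$ with a good cut-off gives $\Gamma_u(B_r(z))=o(r^{n-2})$ at every point $z$. So it suffices to show that $S=\{\Theta\leq1-\epsilon,\ \det G>0\}$ has $\sigma$-finite $\HH^{n-2}$ measure, for each $\epsilon>0$.

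Let $z_i\to z$ be distinct points of $S$, and blow up at $z$ by $d(z_i,z)^{-1}$. The rescaled $u$ subconverges to a harmonic map with constant invertible Gram matrix. It splits the tangent cone as $\RR^{n-2}\times C$. The density is less than and close to $1$, so $C$ is the cone over a circle. The limit of $z_i$ has density at most $1-\epsilon$, hence lies in $\RR^{n-2}\times\{\text{vertex}\}$. Thus $\liminf|u(z_i)-u(z)|/d(z_i,z)>0$. It follows that $S$ is a countable union of sets on which $u$ is bi-Lipschitz.
\end{proof}

\begin{theorem}\label{thm key}
There are $\epsilon_0,t_0>0$, depending only on $n$, with the following property. Let $x$ be near $\Omega$, $r\leq1$, and let $u:B_{20r}(x)\to\RR^{n-2}$ be an $\epsilon_0$-splitting map. Let $G(t)$ be the Gram matrix of its heat flow, cut off as in \eqref{linear}. For $t\leq t_0r^2$,
\[
\int_{B_{2r}(x)\cap\{G(t)\geq\Id/2\}}\ell\,d\mu_t\lesssim\Gamma_u(B_{10r}(x))+r^{n-2}(t/r^2)^{1/4}.
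\]
Moreover, the left side tends to $0$ as $t\to0$.
\end{theorem}

\begin{proof}
All previous estimates persist under rescaling, so assume $r=1$. Balls are centered at $x$ and times are at most $t_0$. Put $\Gamma=\Gamma_u(B_{10})$, $h=\nabla^2u(s)$ and $J=\det G(s)$. We write $O_*(a)$ for a quantity bounded by $CJ^{-m}a$, where $m=m(n)$ is fixed large enough for all the terms below.

\step{1} \emph{The quadratic terms.} Define
\[
\mathfrak h=(A_s|\nabla^2u|^p)^{1/p},\qquad b(\cdot,t)=\int_0^t(t/s)^\sigma(A_{t,s}|Rm|^{p'})^{1/p'}ds .
\]
By \eqref{hess} and interior estimates,
\[
|h|+\sqrt s|\nabla h|\lesssim\min\{\mathfrak h,s^{-1/2}\},\qquad s|Rm|+s^{3/2}|\nabla Rm|\lesssim b .
\]
By \eqref{decay}, $b\lesssim1$, and the average of $b(\cdot,s)$ on a ball of radius $\rho\geq\sqrt s$ is $O((s/\rho^2)^{2/5})$. So $b\,d\mu_s\,ds/s$ is a Carleson measure. The non-tangential maximal function of $\mathfrak h^p$ is bounded by the maximal function of $|\nabla^2u|^p$, and $p<2$. The Carleson embedding and maximal theorems therefore give
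\[
\sup_{s\leq t}\int_{B_8}\mathfrak h^2d\mu_s+\int_0^t\!\!\int_{B_8}b\,\mathfrak h^2d\mu_s\frac{ds}s\lesssim\Gamma+t,
\]
where $t$ accounts for the exponentially small contribution from outside $B_{10}$. Integrate $(\Box-R)|h|^2\leq-2|\nabla h|^2+C|Rm||h|^2$ against a cut-off. We find that
\begin{equation}\label{e}
e:=|\nabla h|^2+b\,\mathfrak h^2/s+\mathfrak h^2+1\qquad\text{satisfies}\qquad\int_0^t\!\!\int_{B_7}e\,d\mu_s\,ds\lesssim\Gamma+t .
\end{equation}

\step{2} \emph{The linear term.} Let $\Pi$ be the orthogonal projection to the span of the $\nabla u^a$. Put $D=|G^{-1/2}Rm(\nabla u,\cdot,\cdot,\cdot)|$, so that $D\lesssim|G^{-1/2}\nabla h|$ by the Ricci identity. The kernel of $\Pi$ has dimension two. Hence the Einstein tensor $\mathcal E=Rc-\frac R2g$ satisfies
\begin{equation}\label{twodim}
\mathcal E=-\tfrac R2\Pi+O(D),\qquad Rc=\tfrac R2(g-\Pi)+O(D).
\end{equation}
The evolution of the Ricci tensor is
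\[
(D_s-\Delta-R)Rc=S,\qquad S_{ij}=2R_{ikjl}\mathcal E^{kl}=O(|R|D+D^2),
\]
and the block $\Pi S\Pi$ equals $-R\,\Pi(R_{\cdot k\cdot l}\Pi^{kl})\Pi+O(D^2)$.

Write $\nabla^a$ for the derivative along $\nabla u^a$, and $h^{bcd}=h^b(\nabla u^c,\nabla u^d)$. Then
\begin{gather*}
Rm(\nabla u^a,\nabla u^c,\nabla u^b,\nabla u^d)=\pm(\nabla^ah^{bcd}-\nabla^ch^{bad})+O(|h|^2),\\
2h^{bcd}=\nabla^cG^{bd}+\nabla^dG^{bc}-\nabla^bG^{cd}.
\end{gather*}
The three projections contribute three factors $G^{-1}$. So there are functions $\phi_{abc}$, symmetric in $a,b$, each a sum of terms $J\cdot(\text{polynomial in }G)\cdot\nabla^dG^{ef}$, such that
\[
\Pi S\Pi=J^{-4}R\,(\nabla^c\phi_{abc})\,du^a\otimes du^b+O_*(e).
\]
Since $\dv\mathcal E=0$,
\[
\dv(2\phi\,\mathcal E\nabla u^c)=-R\nabla^c\phi+2Rc(\nabla u^c,\nabla\phi)+2\phi\langle\mathcal E,h^c\rangle .
\]
For $\phi=\phi_{abc}$ the last two terms are $O(e)$. Indeed $|Rc(\nabla u^c)|\lesssim\min\{|\nabla h|,|Rm|\}$ and $|\nabla\phi|\lesssim|\nabla h|+|h|^2$. Let $\zeta_1$ be a cut-off equal to $1$ on $B_6$ and supported in $B_7$, and put $\mathcal V_{ab}=2\zeta_1\phi_{abc}\mathcal E\nabla u^c$. Then
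\begin{equation}\label{div}
|\mathcal V|\lesssim J|Rc||\nabla G|,\qquad\Pi S\Pi=-J^{-4}(\dv\mathcal V_{ab})\,du^a\otimes du^b+O_*(e)\ \text{ on }B_6 .
\end{equation}

\step{3} \emph{The corrector.} We solve $(\Box-R)Y_{ab}=\dv\mathcal V_{ab}$ by
\[
Y_{ab}(z,t)=-\int_0^t\!\!\int\langle\nabla_yP(z,t;y,s),\mathcal V_{ab}(y,s)\rangle\,d\mu_s(y)\,ds .
\]
The gradient $|\nabla_yP|$ obeys \eqref{gauss} with an additional factor $(t-s)^{-1/2}(t/s)^\sigma$. For $s\geq t/2$ this is an interior estimate. For $s\leq t/2$ it follows by comparison, because $(\partial_s+\Delta_y)P=0$ implies $(\partial_s+\Delta_y)|\nabla_yP|\geq-\frac\sigma s|\nabla_yP|$.

We have $|\mathcal V|+\sqrt s|\nabla\mathcal V|\lesssim(|Rm|+\sqrt s|\nabla Rm|)\mathfrak h$. By H\"older's inequality and interior estimates, the integral converges and $|Y|+\sqrt s|\nabla Y|\lesssim b\,\mathfrak h/\sqrt s$. In particular
\begin{equation}\label{Ypoint}
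|Y|^2+|\nabla Y||h|+|Y||h|^2\lesssim e .
\end{equation}
We claim that also
\begin{equation}\label{YL1}
\|Y(t)\|_{L^1(\mu_t)}\lesssim\Gamma+t^{1/4},\qquad\lim_{t\to0}\|Y(t)\|_{L^1(\mu_t)}=0 .
\end{equation}

On $X$ we have $|\Delta G|\lesssim\Gamma_u$. The gradient bounds for the Green function and for harmonic functions give
\[
|\nabla G|(y)\lesssim1+\int_{B_{10}}d(y,z)^{1-n}d\Gamma_u(z)\qquad(y\in B_9).
\]
By \eqref{gram} and the Sobolev-Poincar\'e inequality (note $q<\frac n{n-1}$), it follows that
\[
|\nabla G|(y,s)\lesssim1+\int_{B_{10}}(d(y,z)+\sqrt s)^{1-n}d\Gamma_u(z)\qquad(y\in B_7).
\]
Hence $\|\mathcal V(s)\|_{L^1}\lesssim s^{-1/10}+s^{-1/2}\int_{B_{10}}\kappa(z,s)\,d\Gamma_u(z)$, where
\[
\kappa(z,s)=\sqrt s\int_{B_7}J|Rc|\,(d(y,z)+\sqrt s)^{1-n}d\mu_s(y).
\]
By Corollary \ref{cor L1}, the annulus of radius $2^j\sqrt s$ contributes $O(2^{-4j/5})$ to $\kappa$. So $\kappa\lesssim1$.

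For fixed $j$ this contribution tends to $0$ with $s$ in two cases. If $\det G(z)=0$, then $J\to0$ there by \eqref{linear}. If $\Theta(z)=1$, then $s|Rm|\to0$ there, by \eqref{hess} applied to splitting maps to $\RR^n$ whose errors tend to $0$. By Lemma \ref{lem null}, $\kappa(z,s)\to0$ for $\Gamma_u$-almost every $z$. Now \eqref{YL1} follows from
\[
\|Y(t)\|_{L^1}\lesssim\int_0^t(t-s)^{-1/2}(t/s)^\sigma\|\mathcal V(s)\|_{L^1}ds .
\]

\step{4} \emph{The differential inequality.} On $B_6$ put
\[
T=Rc-Kg+J^{-4}Y_{ab}\,du^a\otimes du^b,\qquad\ell_T=(-\lambda_{\min}(T))_+ .
\]
By \eqref{evolution}, \eqref{div} and \eqref{Ypoint},
\[
(D_s-\Delta-R)T=S-\Pi S\Pi+KRg+O_*(e).
\]
Let $Tv=-\ell_Tv$ with $|v|=1$ and $\ell_T>0$, and put $v^\perp=v-\Pi v$. By \eqref{twodim},
\[
(\tfrac R2+\ell_T)v^\perp+\ell_T\Pi v=O(D+J^{-4}|Y|+1).
\]
Since $R\geq-C$ by Proposition \ref{prop scalar}, we get
\[
\ell_T+|R||v^\perp|\lesssim D+J^{-4}|Y|+1 .
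\]
Therefore $|(S-\Pi S\Pi)(v,v)|\lesssim(|R|D+D^2)|v^\perp|=O_*(e)$. It follows that
\begin{equation}\label{subsol}
(\Box-R)\ell_T\leq O_*(e)+|R|
\end{equation}
in the barrier sense, and hence in the sense of distributions.

\step{5} \emph{The weight.} Put
\[
F=J^{m\zeta_1},\qquad V=F^{-1}|(\partial_s+\Delta)F|+C_1\zeta_1D,
\]
with $C_1=C_1(n)$ large. Note that $\partial_sG$ and $\Delta G$ are sums of terms $h*h$ and $\nabla u*\nabla h$. So $V\lesssim|G^{-1/2}\nabla h|+|G^{-1/2}h|^2$ on $B_6$. Where $\zeta_1$ is not constant, the additional terms are $O(s^{-1/2}|\log s|)$. Apply \eqref{linear} to all linear combinations of the $u^a$. It shows that $V$ satisfies the hypothesis of Lemma \ref{lem weight} if $\epsilon_0,t_0$ are small.

Fix $t\leq t_0$, and solve $(\partial_s+\Delta)H=VH$ with $H(t)=F(t)$. The maximum principle gives $H\leq F$, and gradient estimates give $|\nabla H|\lesssim F/\sqrt s$. Thus $H\cdot O_*(e)=O(e)$ on $B_6$. There we also have $V+V\ell_T=O_*(e)$; for the term $|h|^2\ell_T$ use $\ell_T\lesssim|Rm|+J^{-4}|Y|+1$.

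Let $\zeta$ equal $1$ on $B_2$ and be supported in $B_3$. Integrate \eqref{subsol} against $H\zeta$, using \eqref{dual}. The cut-off terms are bounded by Corollary \ref{cor L1} and \eqref{YL1}. We obtain
\begin{equation}\label{almost}
\int\ell F\zeta\,d\mu_t\lesssim\liminf_{s\to0}\int_{B_3}\ell H\,d\mu_s+\int_0^t\!\!\int_{B_7}e\,d\mu_s\,ds+\|Y(t)\|_{L^1}+t^{1/4}.
\end{equation}
By \eqref{e} and \eqref{YL1}, both conclusions follow once we show that the first term on the right vanishes.

\step{6} \emph{The initial value.} In this step constants may depend on $H$. By \eqref{twodim}, $(\Box-R)R=2|Rc|^2-R^2\geq-C|R|D$. Since $R\geq-C$ and $C_1$ is large, $(\Box-R)R+VR\geq-CV$ on $B_6$. As $VH$ is integrable, \eqref{dual} with a cut-off gives
\begin{equation}\label{RH}
\sup_{s\leq t}\int_{B_5}|R|H\,d\mu_s<\infty .
\end{equation}
We also know that $\int_0^t\int_{B_5}D^2H\,d\mu_s\,ds<\infty$.

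Fix small $\tau,\theta>0$ and large $L$. Let $U_s$ be the set of $z\in B_3$ such that $s'|R|\leq\tau$ on $B_{L\sqrt s}(z)$ at all times $s'\in[\theta s,s]$. In Proposition \ref{prop quadratic} use $|Rm|^2\lesssim R^2+D^2$ on $B_5$; the rest of $M$ contributes $o(1)$. The term $D^2$ contributes $o(1)$ after integration against $H$. Split the term $R^2$ into three parts: times below $\theta s$, distances above $L\sqrt s$, and the remainder. By \eqref{fubini} and \eqref{RH},
\[
\limsup_{s\to0}\int_{U_s}\ell H\,d\mu_s\leq C(\theta^{1/2}+e^{-L/4}+\tau).
\]

If $z\in B_3\setminus U_s$, the derivative bounds in \eqref{basic} give
\[
s^{-n/2}\int_{\theta s/2}^s\int_{B_{2L\sqrt s}(z)}|R|\,d\mu_{s'}\,ds'\geq c(\tau,\theta)>0 .
\]
By \eqref{RH} and Lemma \ref{lem weight}, $\int_{B_3\setminus U_s}H\,d\mu_s\leq C(\tau,\theta,L)s$. Since $\ell\lesssim D+1$,
\[
\int_{B_3\setminus U_s}\ell H\,d\mu_s\leq C(\tau,\theta,L)\Big(s\int_{B_3}(D^2+1)H\,d\mu_s\Big)^{1/2}.
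\]
The right side tends to $0$ along a sequence $s\to0$. Finally let $\tau,\theta\to0$ and $L\to\infty$. So the first term on the right of \eqref{almost} is zero.
\end{proof}

\section{The existence of smooth approximations}\label{sec existence}

\subsection{The Hardy inequality}

We identify a ball $B_r(x)$ near $\Omega$ with a Euclidean ball by a $\Psi r$-Gromov-Hausdorff approximation. Points $x_0,\dots,x_{n-2}\in B_r(x)$ are \textbf{$\vartheta$-independent} if each lies at distance at least $\vartheta r$ from the affine span of the previous ones. The next lemma is the sharp cone-splitting theorem of \cite{CJN} in our setting. We include a proof because $X$ is not smooth.

\begin{lemma}\label{lem sharp}
Fix $\vartheta=\vartheta(n)>0$. Near $\Omega$ there is a function $W(x,r)\geq0$ with
\[
\sum_{j\geq0}W(x,2^{-j})\leq\Psi
\]
and the following property. If $r\leq1$ and $x_0,\dots,x_{n-2}\in B_r(x)$ are $\vartheta$-independent, then there is an $\epsilon_0$-splitting map $u:B_{20r}(x)\to\RR^{n-2}$ with
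\[
r^{2-n}\Gamma_u(B_{10r}(x))\lesssim\sum_iW(x_i,r).
\]
\end{lemma}

\begin{proof}
By \eqref{bochner}, $\gamma(f)=\Gamma_2(f)-K|\nabla f|^2-\frac1n(\Delta f)^2$ is a non-negative quadratic form with values in measures. Let $\mathsf p_t=e^{f_t}$ be the heat kernel of $X$ with pole $x$, and put
\begin{gather*}
\mathcal S(t)=\int\mathsf p_tf_t\,d\HH^n+\tfrac n2\log(4\pi et),\\
w(x,t)=2t^2\int\mathsf p_t\,d\gamma(f_t)+\frac{2t^2}n\int\mathsf p_t\Big(\Delta f_t+\frac n{2t}\Big)^2d\HH^n .
\end{gather*}
The Fisher information $\mathcal I=\int\mathsf p_t|\nabla f_t|^2$ satisfies $t\mathcal S'=\frac n2-t\mathcal I$ and $\mathcal I'=-2\int\mathsf p_t\,d\Gamma_2(f_t)$. The integrations by parts are justified by good cut-offs and the heat kernel estimates. It follows that
\[
(t\mathcal S)''=w/t+2Kt\mathcal I .
\]
By stability of heat kernels, $|\mathcal S|\leq\Psi$ for $t\leq8$. So each dyadic interval contains a time at which $|(t\mathcal S)'|\leq\Psi$. Integrating between such times gives $\int_0^4w\,dt/t\leq\Psi$. We set
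\[
W(x,r)=\int_{r^2}^{4r^2}w(x,t)\frac{dt}t+|K|r^2 .
\]

Rescale so that $r=1$. Choose $t_i\in[1,4]$ with $w(x_i,t_i)\leq W(x_i,1)$, and let $f_i$ be the function $f_{t_i}$ for the pole $x_i$. Solve $\Delta v_i=n+2t_i\Delta f_i$ on $B_{100}(x)$ with zero boundary values. By the heat kernel lower bound, $\|\Delta v_i\|_{L^2}^2\lesssim W(x_i,1)$. Testing $\Gamma_2(v_i)$ with a cut-off gives $\gamma(v_i)(B_{50}(x))\lesssim W(x_i,1)$. So $b_i=v_i-2t_if_i$ satisfies
\[
\Delta b_i=n,\qquad\gamma(b_i)(B_{50}(x))\lesssim W(x_i,1).
\]
The functions $b_i-b_0$ are harmonic, and $\gamma(b_i-b_0)\leq2\gamma(b_i)+2\gamma(b_0)$. Up to constants they are $\Psi$-close to the linear functions $\langle\cdot,x_0-x_i\rangle$. Multiplying by a matrix of norm $C(n,\vartheta)$ gives $u$.
\end{proof}

Define the Riesz potential $If(x)=\int d(x,y)^{1-n}\chi(d(x,y))f(y)\,d\HH^n(y)$, where $\chi$ is a continuous cut-off equal to $1$ on $[0,20]$ and vanishing beyond $30$. For a finite measure $\nu$ near $\Omega$, let $\|\nu\|$ be the best constant in
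\[
\int(If)^2d\nu\leq\|\nu\|\int f^2d\HH^n .
\]
The following criterion uses the dyadic energies of Wolff and Kerman-Sawyer \cite{KS}.

\begin{prop}\label{prop criterion}
Assume $\|\nu\|<\infty$. Suppose that for all $r=2^{-j}\leq1$, all $x$ within distance $1$ of the support of $\nu$, and all $\epsilon_0$-splitting maps $u:B_{20r}(x)\to\RR^{n-2}$,
\[
\nu(B_r(x))\leq a\,\Gamma_u(B_{10r}(x))+\epsilon_j'\,r^{n-2}.
\]
Then $\|\nu\|\leq\Psi a+C\sum_j\epsilon_j'$.
\end{prop}

\begin{proof}
Let $0\leq\varphi\in L^2(\nu)$ and $\nu'=\varphi\nu$. Let $\mathcal B_j$ be the family of balls of radius $2^{-j}$ centered on a maximal $2^{-j}$-separated set. For $B\in\mathcal B_j$ put $E(B)=2^{j(n-2)}\nu'(B)^2$, and let $E=\sum_j\sum_{B\in\mathcal B_j}E(B)$. The kernel of $I\circ I$ is comparable to $d^{2-n}$ near the diagonal. So $E$ is comparable to $\|I\nu'\|_{L^2}^2$, and in particular is finite. By duality it suffices to show
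\begin{equation}\label{energy}
E\leq\Big(\Psi a+C\sum_j\epsilon'_j\Big)\int\varphi^2d\nu .
\end{equation}

Fix a small $\vartheta=2^{-l}$, and let $B\in\mathcal B_j$ have radius $r$. First suppose that at least half of $\nu'(B)$ lies within $\vartheta r$ of an $(n-3)$-plane. This part is covered by $C\vartheta^{3-n}$ balls of $\mathcal B_{j+l}$. By Cauchy-Schwarz,
\[
E(B)\leq C\vartheta\sum_{B'\in\mathcal B_{j+l},\ B'\cap B\neq\emptyset}E(B').
\]
We fix $\vartheta(n)$ so small that all such balls together contribute at most $E/2$.

Otherwise, choose $W_*$ so that $\{W(\cdot,r)\leq W_*\}$ carries at least $\frac34$ of $\nu'(B)$, and $\{W(\cdot,r)\geq W_*\}$ at least $\frac14$. The first set is not within $\vartheta r$ of any $(n-3)$-plane, so it contains $n-1$ points that are $\vartheta$-independent. Lemma \ref{lem sharp} gives $r^{2-n}\nu(B)\lesssim aW_*+\epsilon'_j$. By Cauchy-Schwarz on the second set,
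\[
E(B)\lesssim(aW_*+\epsilon_j')\int_{B\cap\{W\geq W_*\}}\varphi^2d\nu\leq\int_B(aW(\cdot,r)+\epsilon'_j)\varphi^2d\nu .
\]
Summing over $B$ and $j$ gives \eqref{energy}.
\end{proof}

\begin{theorem}\label{thm hardy}
Let $\Omega'$ be the $\frac12$-neighborhood of $\Omega$. As $t\to0$ we have $\int_{\Omega'}\ell\,d\mu_t\to0$, and uniformly for $\varphi\in C_c^\infty(M)$,
\[
\int_{\Omega'}\ell\varphi^2d\mu_t\leq\Psi\int|\nabla\varphi|^2d\mu_t+o(1)\int\varphi^2d\mu_t .
\]
\end{theorem}

\begin{proof}
\step{1} Let $\nu_t$ be the measure on the $1$-neighborhood of $\Omega$ with density $t^{-n/2}\int_{B_{\sqrt t}(x)}\ell\,d\mu_t$ with respect to $\HH^n$. This density is $O(\eta/t)$, so $\|\nu_t\|<\infty$.

Let $u$ and $t\leq t_0r^2$ be as in Theorem \ref{thm key}, and put $f=|\nabla^2u|\mathbf 1_{B_{10r}(x)}$. For $y\in B_r(x)$, telescoping the Poincar\'e inequality and using \eqref{linear} gives
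\[
|G(t)-\Id|\leq\tfrac14+C\,If(y)\qquad\text{on }B_{\sqrt t}(y),
\]
provided $\epsilon_0,t_0$ were chosen small. So either $G(t)\geq\Id/2$ on $B_{\sqrt t}(y)$, or $If(y)\geq c(n)$. Hence
\begin{equation}\label{split}
\nu_t(B_r(x))\lesssim\int_{B_{2r}(x)\cap\{G(t)\geq\Id/2\}}\ell\,d\mu_t+\int(If)^2d\nu_t .
\end{equation}
The last term is at most $\|\nu_t\|\Gamma_u(B_{10r}(x))$. We also have the trivial bound $\nu_t(B_r(x))\lesssim\eta r^n/t$. By Theorem \ref{thm key}, Proposition \ref{prop criterion} applies with
\[
a=C(1+\|\nu_t\|),\qquad\epsilon'_j=C\min\{\eta4^{-j}/t,\ (4^jt)^{1/4}\}.
\]
Since $\sum\epsilon'_j\lesssim\eta^{1/5}$, we get $\|\nu_t\|\leq\Psi(1+\|\nu_t\|)$. Thus $\|\nu_t\|\leq\Psi$.

\step{2} Let $\nu$ be a weak limit of $\nu_t$ along a sequence $t\to0$. For bounded $f$ the potential $If$ is continuous. So $\|\nu\|\leq\Psi$, and by approximation $\int(If)^2d\nu_t\to\int(If)^2d\nu$ for all $f\in L^2$. Let $t\to0$ in \eqref{split}, and use the second conclusion of Theorem \ref{thm key}. We get
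\[
\nu(B_r(x))\lesssim\|\nu\|\,\Gamma_u(B_{10r}(x)).
\]
Proposition \ref{prop criterion} now gives $\|\nu\|\leq\Psi\|\nu\|$, so $\nu=0$. This proves the first claim.

\step{3} Given $\varphi$, let $\bar\varphi$ be the function on $X$ obtained by joining its $\mu_t$-averages on balls of radius $\sqrt t$ with a Lipschitz partition of unity. The Poincar\'e inequality of $g(t)$ at scale $\sqrt t$ gives $\int|\nabla\bar\varphi|^2d\HH^n\lesssim\int|\nabla\varphi|^2d\mu_t$. With $t\ell\lesssim\eta$ it also gives
\[
\int_{\Omega'}\ell\varphi^2d\mu_t\lesssim\int\bar\varphi^2d\nu_t+\eta\int|\nabla\varphi|^2d\mu_t .
\]
On $X$ we have $|\bar\varphi(x)|\lesssim I|\nabla\bar\varphi|(x)+\|\varphi\|_{L^2(\mu_t)}$. The inequality follows from $\|\nu_t\|\leq\Psi$ and $\nu_t(X)\to0$.
\end{proof}

\subsection{The smooth metrics obtained by time change}

We can now prove the main theorem.

\begin{theorem}\label{thm main}
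For $n\geq3$ and $N>n$ there is $\delta=\delta(n,N)>0$ with the following property. Let $(X,d,\HH^n)$ be an $\RCD(K,n)$ space, and let $\Omega$ be open with compact closure in $\mathcal R_\delta$. Then $\Omega$ has a smooth structure, smooth metrics $g_i$, and smooth positive measures $m_i$ such that:
\begin{enumerate}
\item[(a)] $Rc_N(g_i,m_i)\geq(K-\frac1i)g_i$;
\item[(b)] $m_i\to\HH^n$ in total variation, and each point of $\Omega$ has a neighborhood on which $d_{g_i}\to d$ uniformly.
\end{enumerate}
For $N=n+2$ there are also metrics on $\Omega\times\mathbb S^2$ with $Rc\geq K-\frac1i$, for which the projection to $(\Omega,g_i)$ is a Riemannian submersion. Its fibers have diameter at most $\frac1i$, and it pushes the volume to a multiple of $m_i$.

In particular, if $X=\mathcal R_{\delta(n,n+2)}$ is compact, then $X$ is the measured Gromov-Hausdorff limit of closed $(n+2)$-manifolds with $Rc\geq K-\frac1i$, after normalizing the measures.
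\end{theorem}

\begin{proof}
\step{1} For smooth $f$, put $\tilde g=e^{2f}g(t)$ and $\tilde m=e^{2f}\mu_t$. The conformal change formulas give (compare \cite{St})
\begin{equation}\label{timechange}
Rc_N(\tilde g,\tilde m)=Rc-(\Delta f)g-c_N\,df\otimes df,\qquad c_N=\frac{(n-2)(N-2)}{N-n},
\end{equation}
where the right side is computed with $g=g(t)$. Let $\Lambda=2c_N+2n$. Choose $\delta$ so that $\Lambda\Psi\leq\frac14$ for the $\Psi$ of Theorem \ref{thm hardy}.

Choose a smooth $k_1\geq0$, supported in $\Omega'$, with $k_1\leq\ell+t$ everywhere and $k_1\geq\ell$ on $\Omega$. Let $\tau=\tau(t)\to0$ so slowly that $\int k_1\,d\mu_t=o(\tau)$ and
\[
\Lambda\int k_1\varphi^2d\mu_t\leq\frac12\int(|\nabla\varphi|^2+\tau\varphi^2)\,d\mu_t\qquad\text{for all }\varphi\in W^{1,2}(M).
\]
By the Lax-Milgram theorem there is a smooth solution $\varphi_1\in W^{1,2}(M)$ of
\[
-\Delta\varphi_1+\tau\varphi_1=\Lambda k_1(1+\varphi_1).
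\]
Testing with its negative part shows $\varphi_1\geq0$. Testing with $\varphi_1$ shows $\tau\|\varphi_1\|^2_{L^2}\leq2\Lambda\int k_1\,d\mu_t$, so $\varphi_1\to0$ in $L^2(\mu_t)$. The function $f_1=\Lambda^{-1}\log(1+\varphi_1)\geq0$ satisfies
\[
\Delta f_1+\Lambda|\nabla f_1|^2\leq-k_1+\tau,\qquad\|e^{f_1}-1\|_{L^2\cap L^{4n}(\mu_t)}\to0 .
\]

If $K>0$ we need a second correction. Let $k_2=K_+(e^{2f_1}-1)\zeta$, where $\zeta=1$ on $\Omega$ and is supported in $\Omega'$. Then $k_2\to0$ in $L^n(\mu_t)$. Solve $-\Delta\varphi_2+\varphi_2=2\Lambda k_2$ in $W^{1,2}(M)$, so $\varphi_2\geq0$. The discretization in Step (3) of Theorem \ref{thm hardy} transfers the local Sobolev inequality of $Z$ to $(M,g(t))$, uniformly in $t$. By Moser iteration, $\sup\varphi_2\to0$. So $f_2=\Lambda^{-1}\log(1+\varphi_2)$ tends to $0$ uniformly, and
\[
\Delta f_2+\Lambda|\nabla f_2|^2\leq-k_2+o(1).
\]
Put $f=f_1+f_2$. By \eqref{timechange}, on $\Omega$
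\[
Rc_N(\tilde g,\tilde m)\geq(K+k_2-o(1))\,g(t)\geq(K-o(1))\,\tilde g .
\]

\step{2} By Proposition \ref{prop initial} and Step (1), $\tilde m\to\HH^n$ in total variation. Since $f\geq0$, we have $d_{\tilde g}\geq d_t$. The functions $(1-d(x,\cdot))_+$ are uniform limits of compactly supported functions with $L^2$ Hessian and Lipschitz constant $1+o(1)$, obtained from the heat flow of $X$ and a good cut-off. Applying \eqref{lip} to them gives $d_t\geq d-o(1)$, uniformly at distances up to $1$ near $\Omega$.

For the upper bound, fix $x$ and let $\rho_t=d_{\tilde g}(x,\cdot)$. By Proposition \ref{prop initial} and mollification, $|\nabla\rho_t|_X\leq e^{f+C\omega_t}$. By \eqref{omega} and H\"older's inequality, the right side tends to $1$ in $L^{n+1}(\HH^n)$ near $\Omega$. By Morrey's inequality the $\rho_t$ are equicontinuous, uniformly in $x$. Each limit has gradient at most $1$, so it is locally $1$-Lipschitz by the Sobolev-to-Lipschitz property of $X$. Hence $d_{\tilde g}\leq d+o(1)$ locally uniformly. Taking $t=t_i\to0$ fast enough proves (a) and (b). If $\Omega=X$, the distances converge uniformly, since all these metrics are length metrics.

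\step{3} Let $N=n+2$, and write $m_i=e^{-\phi_i}\mathrm{vol}_{g_i}$. As in \cite{Lo}, take the warped product $g_i+\epsilon^2e^{-\phi_i}g_{\mathbb S^2}$. Its horizontal Ricci tensor is $Rc_{n+2}(g_i,m_i)$, and its mixed terms vanish. Its vertical Ricci curvature tends to $+\infty$ uniformly as $\epsilon\to0$, because $g_i$ and $\phi_i$ are smooth near the compact closure of $\Omega$. Choose $\epsilon$ small.
\end{proof}

\begin{cor}
For $n\geq3$ there is $\delta(n)>0$ with the following property. Let $(X,d,\HH^n)$ be an $\RCD(n-1,n)$ space with $\HH^n(X)>(1-\delta)\HH^n(\mathbb S^n)$. Then $X$ is a measured Gromov-Hausdorff limit of closed $(n+2)$-manifolds with $Rc\geq n-1$, after normalizing the measures. This applies to the cross-section of every tangent cone at a $\delta$-regular point of a non-collapsed $\RCD(K,n+1)$ space.
\end{cor}

\begin{proof}
The space $X$ is compact, and Bishop-Gromov gives $\Theta\geq\HH^n(X)/\HH^n(\mathbb S^n)>1-\delta$ everywhere. Apply Theorem \ref{thm main}, and rescale the manifolds by factors tending to $1$. A cross-section at a point of density $\Theta$ is an $\RCD(n-1,n)$ space of volume $\Theta\,\HH^n(\mathbb S^n)$, by \cite{DG}.
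\end{proof}

\end{document}
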